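# Uniqueness of tangent flows for the Kähler–Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the tangent flow at a finite-time singularity of a compact Kähler–Ricci flow is unique. This holds in every dimension, with no assumption on projectivity, volume, symmetry or curvature. The tangent flow depends only on the germ of the complex manifold along the contracted fibre, and it is obtained from that germ by the two-step degeneration conjectured by Sun and Zhang. As an application we prove the Feldman–Ilmanen–Knopf conjecture in all dimensions, for all initial metrics.

## 1. Introduction

Let $X$ be a compact Kähler manifold of dimension $n\ge2$. Let $\partial_t\omega=-\mathrm{Ric}(\omega)$ be a Kähler–Ricci flow on $X$ with maximal time $T<\infty$.

J. Zhang [Zh] proved a weak transcendental base-point-free theorem and deduced that the flow becomes extinct only for Fano initial data. Hacon and Xie [HX] then proved the full theorem: the limiting class is $\Phi^*[\theta]$ for a contraction $\Phi:X\to Y$ onto a normal Kähler space $(Y,\theta)$. Jian and Song [JS1, JS2] proved a Type I bound for the scalar curvature and Gromov–Hausdorff convergence to $Y$. Building on Bamler [Ba], they also showed that the metrics
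$$\omega_s=e^s\,\omega(T-e^{-s}),$$
based at a point $x\in X$, subconverge as $s\to\infty$ to possibly singular shrinking Kähler–Ricci solitons. These limits are the *tangent flows at $x$*. Hallgren and Zhang [HZ] proved that they are algebraic varieties.

Sun and Zhang [SZ, Conjecture 6.8] conjectured that the tangent flow is unique and is determined by the germ of $\Phi$ through a two-step degeneration. The problem is recorded as open in [JS2, Conjecture 1.3]. The answer was known when $Y$ is a point, by Chen–Sun–Wang [CSW] and Han–Li [HL]. Tangent flows of surfaces have been classified [CHM, CCHZ, XZ2]. For the blow-down of a divisor to a smooth point in higher dimensions, the tangent flow had been identified under Calabi symmetry [GS] and under a Type I bound for the full curvature [XZ1].

Put $y=\Phi(x)$ and $X_y=\Phi^{-1}(y)$.

**Theorem A.** *The tangent flow $Z$ at $x$ is unique, up to a holomorphic isometry preserving the soliton potential. It depends only on the germ of the complex manifold $X$ along $X_y$.*

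In particular $Z$ does not depend on the initial metric, as long as the contracted fibre stays the same.

To describe $Z$, let $\mathcal R_m$ be the space of germs along $X_y$ of holomorphic sections of $-mK_X$, and put $\mathcal R=\bigoplus_{m\ge0}\mathcal R_m$. The *weighted volume* of a valuation $\ell$ on this ring is
$$\mathbb W(\ell)=\limsup_{m\to\infty}\ m^{-n}\sum_\lambda e^{-\lambda/m}\dim \mathrm{gr}^\lambda_\ell\,\mathcal R_m .$$
The basic examples are $\ell=v-mA_X(v)$. Here $v$ is a positive multiple of a divisorial valuation centred in $X_y$, and $A_X$ is the log discrepancy. When $Y$ is a point we also allow $v$ to be trivial. These examples belong to the class of *subcanonical* valuations defined in §4.

**Theorem B.** *For a large fixed $r$, the decay rate*
$$\ell(u)=-\lim_{s\to\infty}\frac1s\log\sup_{B_{\omega_s}(x,r)}|u|^2_{\omega_s},\qquad u\in\mathcal R_m,$$
*exists and defines a valuation. Moreover:*

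1. *$\ell$ is the unique minimizer of $\mathbb W$ among subcanonical valuations.*
2. *The ring $\mathrm{gr}_\ell\mathcal R$ is finitely generated and degenerates equivariantly to the anticanonical ring of $Z$. No other shrinker has this property.*
3. *The Gaussian density at $(x,T)$ equals $e^{-n}\mathbb W(\ell)=e^{-n}\inf_v\mathbb W(v-mA_X(v))$.*

**Corollary C.** *Let $M$ be a smooth complete Kähler–Ricci shrinker with bounded scalar curvature. If the germ $(X,X_y)$ is isomorphic to the germ of $M$ along its central fibre, then the tangent flow at $x$ is $M$ and the convergence is smooth. If every fibre of $\Phi$ has such a model with $M$ asymptotically conical, then $|\mathrm{Rm}|\le C/(T-t)$ on $X$.*

*In particular, if $\Phi$ is the blow-up of a smooth point, then the flow is of Type I and its tangent flow along the exceptional divisor is the shrinker of [FIK].*

The formulation in [JS2] also asks that the limit in $Z$ of the marked point $x$ be independent of the subsequence. That point is not part of the data of a tangent flow, and we do not prove this refinement.

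**Method.** The three-circle and Hilbert scheme arguments follow Donaldson–Sun [DS] and [CSW]. The use of convexity follows Berndtsson [B2] and Berman [Be]. The comparison of two degenerations follows Li–Xu [LX] and Li–Wang–Xu [LWX]. For smooth shrinkers, uniqueness, reductivity and K-polystability are due to Esparza–Zhang [EZ]. For algebraic germs, an algebraic two-step degeneration is constructed in [HMQWZ]. We do not use these last two papers.

There are three further ingredients:

* a proof of the equality case of Berndtsson's theorem that works on singular noncompact spaces (Proposition 3.2);
* a multiplier ideal argument that replaces the minimal model program in the comparison of degenerations (Theorem 4.2);
* a gradient estimate that lets us lift sections from $Z$ to $X$ (Lemmas 5.1 and 5.2).

## 2. Results that we use

We write $\Delta=g^{a\bar b}\partial_a\partial_{\bar b}$ and $\mathrm{Sc}=\mathrm{tr}_\omega\mathrm{Ric}$.

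**Definition 2.1.** A *shrinker* is a triple $(Z,\omega,f)$, with $Z$ a normal klt variety of dimension $n$, satisfying the following.

* **(S1)** On $Z^{\rm reg}$, $\omega$ is Kähler, $\mathrm{Ric}+i\partial\bar\partial f=\omega$, and $0\le \mathrm{Sc}\le C$. The field $V=\mathrm{Re}(g^{a\bar b}f_{\bar b}\partial_a)$ is real holomorphic. The metric completion of $Z^{\rm reg}$ is $Z$, the function $f$ is continuous and proper on $Z$, and $\omega$ has locally bounded potentials.
* **(S2)** $Z$ is a polarized Fano fibration. That is, $Z$ is projective over the affine variety $\mathrm{Spec}\,\mathcal O(Z)$ and $-K_Z$ is ample. The field $JV$ generates a compact torus $\mathbb T$ whose complexification acts algebraically, and $V$ has positive weights on $\mathcal O(Z)/\mathbb C$. The fibre over the fixed point is the *central fibre*.
* **(S3)** The Sobolev inequality $\|g\|^2_{2n/(n-1)}\le C(\|dg\|_2^2+\|g\|_2^2)$ holds on $C_c^\infty(Z^{\rm reg})$. Compact sets have finite volume. There are cutoff functions that vanish near $Z^{\rm sing}$, tend to $1$, and have Dirichlet energy tending to $0$ on compact sets.

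We write $\gamma_k$ for the time-$k$ flow of $V$, and $\nu$ for the probability measure proportional to $e^{-f}\omega^n$. Smooth complete Kähler–Ricci shrinkers with bounded scalar curvature satisfy the definition, by [SZ] and [LW].

We take the following facts about the flow from the literature. Most of them come from the recent preprints [HX, JS1, JS2, HZ].

**(F1)** The bundle $-K_X$ is $\Phi$-ample. We have $|\mathrm{Sc}(\omega_s)|\le C$, $\mathrm{Sc}(\omega(t))\ge -C$, and
$$C^{-1}\Phi^*\theta\le\omega(t)\le C(T-t)^{-C}\omega(0).$$
The metrics $\omega_s$ satisfy the Sobolev inequality above uniformly. See [HX], [JS1, Theorem 1.1] and [JS2, §2 and Proposition 3.1].

**(F2)** Let $U$ be a Stein neighbourhood of $y$ on which $\theta$ has a potential, and put $X_U=\Phi^{-1}(U)$. Adding this potential to the Ricci potential of [JS1, Lemma 4.1] gives a function $P$ on $X_U\times[0,T)$ with
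$$\partial_tP=\Delta P,\qquad i\partial\bar\partial P=\omega-(T-t)\mathrm{Ric}.$$
We put $P_s=e^sP(\cdot,T-e^{-s})$, so that $\mathrm{Ric}(\omega_s)+i\partial\bar\partial P_s=\omega_s$.

**(F3)** At time $t'<t$, the conjugate heat measure based at $(p,t)$ has second moment about $p$ at most $C_0^2(t-t')$ [JS2, Lemma 4.1]. By monotonicity of the Wasserstein distance, the distances $d_s$ of $\omega_s$ therefore satisfy
$$d_{s-k}\le e^{-k/2}d_s+2C_0\qquad(k\ge0).$$

**(F4)** Every sequence $s_i\to\infty$ has a subsequence with the following property. There are a simply connected shrinker $Z$ and embeddings $\iota_i$ of an exhaustion of $Z^{\rm reg}$ into $X$ such that, for each $k\in\mathbb R$, the maps $\iota_i\circ\gamma_{-k}$ realize a convergence
$$(X,\omega_{s_i+k},J,x)\to(Z,\omega,J,z_k).$$
The convergence is pointed Gromov–Hausdorff, and smooth on $Z^{\rm reg}$. The conjugate heat measures based at $(x,T)$ converge to $\nu$. See [JS2, Theorem 1.3], [JS1, Theorem 3.1] and [HZ, Theorems A–C]. The scalar curvature and Sobolev bounds pass to $Z$ from (F1).

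**(F5)** Rescale the flow so that $\omega_s$ is its time $-1$ slice. For each $p\in X$ there is a cutoff $\chi$ on $X\times[-1-\delta,-1]$, supported in $B_{\omega_s}(p,\frac12)$, with $\chi(p,-1)\ge\delta$ and $|\chi|+|d\chi|+|\partial_t\chi|+|\Delta\chi|\le C$. The constants $\delta>0$ and $C$ are uniform for large $s$ [BZ, Theorem 1.3].

## 3. Analysis on a shrinker

### 3.1. Homogeneous sections

Fix a shrinker and normalize $f$ by $\mathrm{Sc}+|\partial f|^2=f+n$. Put
$$F=f+n+1\ge1,\qquad dv=\frac{\omega^n}{(2\pi)^nn!},\qquad \Theta(Z)=\int e^{-f}dv .$$
The Gaussian density of $Z$ is $e^{-n}\Theta(Z)$.

We identify a metric $\phi'$ on $-K_Z$ with the volume form $e^{-\phi'}$, and define $\phi$ by $e^{-\phi}=\nu$. The curvature of $\phi$ is $\omega$. It is a locally bounded metric on $Z$, by (S1) and normality. For a section $\sigma$ of $-mK_Z$ set
$$\|\sigma\|^2_{\phi'}=\int|\sigma|^2e^{-(m+1)\phi'}.$$

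The ring $R=R(Z)=\bigoplus_{m\ge0}H^0(Z,-mK_Z)$ is finitely generated. Its degree $m$ part $R_m$ is the direct sum of the finite-dimensional spaces
$$R_{m,\lambda}=\{\sigma:\gamma_k^*\sigma=e^{\lambda k/2}\sigma\},$$
and $R_{0,0}=\mathbb C$. These are the weight spaces of $\mathbb T$. Every holomorphic section has a Fourier expansion $\sum\sigma_\lambda$ with $\sigma_\lambda\in R_{m,\lambda}$.

For $\sigma\in R_{m,\lambda}$ the soliton equation gives
$$VF=F-1-\mathrm{Sc},\quad \mathcal L_Vdv=(n-\mathrm{Sc})dv,\quad \mathcal L_V\nu=-f\nu,\quad V\log(|\sigma|^2e^{-m\phi})=\lambda-mf. \tag{3.1}$$
Outside a compact set, every point is $\gamma_k(p)$ with $k\ge0$ and $p$ in a fixed high level set of $F$. There $F\asymp e^k$, because $\mathrm{Sc}$ is bounded. Integrating (3.1) gives
$$\mathrm{vol}\{F\le a\}\le Ca^n,\qquad |\sigma|^2e^{-m\phi}\le C_\sigma F^{C_\sigma}e^{-mF}. \tag{3.2}$$
Backward orbits are relatively compact and $f\ge-n$, so (3.1) also gives $\lambda\ge-nm$. Hence $\deg=\lambda+(n+1)m$ is a positive grading of $R$.

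Put $\phi^{[k]}=\gamma_k^*\phi+(n+1)k=\phi+\int_0^kF\circ\gamma_{k'}\,dk'$. For $k\ge0$, (3.1) gives
$$\begin{gathered}\phi^{[k]}-\phi\le(e^k-1)F,\\ -(1-e^{-k})F-Ck\le\phi^{[-k]}-\phi\le-(1-e^{-k})(F-1)-k.\end{gathered} \tag{3.3}$$

For each $m\ge1$, let $\{\sigma_j\}$ be a $\phi$-orthonormal basis of $R_m$ with $\sigma_j\in R_{m,\lambda_j}$. Set
$$p_j=\frac{e^{-\lambda_j/m}}{\sum_l e^{-\lambda_l/m}},\qquad \varepsilon_j=C\log(m+1)+\frac{|\lambda_j|}m ,$$
where $C$ is a large constant.

**Lemma 3.1.**

(a) *$\sup|\sigma_j|^2e^{-m\phi}\le e^{\varepsilon_j}$, and $\frac1m\log\sum|\sigma_j|^2\to\phi$ on $Z^{\rm reg}$.*

(b) *$\#\{j:\lambda_j\le am\}\le Ca^nm^n$ for $a\ge1$. Also $m^{-n}\sum e^{-\lambda_j/m}\to\Theta(Z)$ and $\sum p_j\lambda_j/m\to0$.*

(c) *Suppose that $|\psi|\le CF$ and $|a_j|\le C\deg\sigma_j$, and that*
$$\phi+\psi\ge\tfrac1m(\log|\sigma_j|^2+a_j-\varepsilon_j)$$
*for all $m$ and $j$. Then $\int\psi\,d\nu\ge\limsup_m\sum p_ja_j/m$.*

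*Proof.* For a unit vector $\sigma\in R_m$ write $|\sigma|^2e^{-(m+1)\phi}=\rho\,dv$. Then $\rho$ is bounded and $\Delta\log\rho\ge-n(m+1)$. Moser iteration, justified by (S3) and (3.2), gives $\rho\le Cm^n$. So the Bergman function $b_m=\sum\rho_j$ satisfies $b_m\le Cm^n$.

The usual peak section argument gives $m^{-n}b_m\to1$ pointwise on $Z^{\rm reg}$. Here one solves $\bar\partial$ on a smooth affine open set; the resulting $L^2$ sections extend to $Z$. This proves the second claim of (a). By (3.1), the supremum of $|\sigma_j|^2e^{-m\phi}=\Theta\rho_je^f$ may be taken over $\{f\le\max(\lambda_j/m,C)\}$. This proves the first claim.

Let $\mu_j=\rho_jdv$ and $c_j=\lambda_j/(m+1)$. By (3.1),
$$\int Vg\,d\mu_j=(m+1)\int g\,(f-c_j)\,d\mu_j .$$
Take $g=1$, $g=f$ and $g=e^{-\beta f}$ with $0\le\beta\le1$, and use $0\le Vf\le f+n$. The last choice shows that the mean of $f+n$ for the measure $e^{-\beta f}\mu_j$ is at least $(c_j+n)/2$, and we integrate this in $\beta$. The results are
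$$\int f\,d\mu_j=c_j,\qquad \int(f-c_j)^2d\mu_j\le\frac{c_j+n}{m+1},\qquad \int e^{-f}d\mu_j\le Ce^{-c_j/2}. \tag{3.4}$$

If $c_j\le a$, then at least half the mass of $\mu_j$ lies in $\{F\le2(a+n+1)\}$. The counting bound in (b) now follows from $b_m\le Cm^n$ and (3.2).

Next, $|e^{-c}-e^{-f}|\le|f-c|(e^{-c}+e^{-f})$. With (3.4) and Cauchy–Schwarz, this gives
$$\int|e^{-\lambda_j/m}-e^{-f}|\,F\,d\mu_j\le Cm^{-1/2}e^{-c_j/8}.$$
Sum over $j$ using the counting bound, and apply dominated convergence to $m^{-n}b_m$. For every $\psi$ with $|\psi|\le CF$ we obtain
$$m^{-n}\sum_je^{-\lambda_j/m}\int\psi\,d\mu_j\longrightarrow\int\psi e^{-f}dv. \tag{3.5}$$
The choices $\psi=1$ and $\psi=f$ finish (b), since $\int f\,d\nu=0$.

For (c), integrate the hypothesis against $\mu_j$. The term $\int\log(|\sigma_j|^2e^{-m\phi})\,d\mu_j$ is the entropy of $\mu_j$ relative to $\nu$, so it is nonnegative. Thus $\int\psi\,d\mu_j\ge(a_j-\varepsilon_j)/m$. Average with the weights $p_j$, and use (3.5) and $\sum p_j\varepsilon_j/m\to0$. ∎

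### 3.2. Convexity and its equality case

An *admissible path* is a family $\phi_t$, $0\le t\le1$, of $\mathbb T$-invariant metrics on $-K_{Z^{\rm reg}}$, continuous in $t$, with two properties. First, $\phi_{\mathrm{Re}\,\zeta}(z)$ is plurisubharmonic (psh) in $(z,\zeta)$. Second, for some $\epsilon>0$,
$$-(1-\epsilon)F-C\le\phi_t-\phi\le CF. \tag{3.6}$$
We write $\|\cdot\|_t=\|\cdot\|_{\phi_t}$ and $L(t)=-\log\int e^{-\phi_t}$. By (3.2), these norms are finite on $R_m$ and continuous in $t$. For $m\ge1$ the functions $|\sigma|^2e^{-m\phi_t}$ are bounded.

We use Berndtsson's positivity theorem [B1] in the following form.

> **(B)** Let $\phi_\zeta$ be jointly psh, continuous in $\zeta$ and $\mathbb T$-invariant, and let it satisfy (3.6). For every holomorphic family of linear forms on $R_{m,\lambda}$, the logarithm of the norm dual to $\|\cdot\|_{\phi_\zeta}$ is subharmonic.

To see this, apply the optimal $L^2$ extension theorem [GZ1] on the product of a disc and a smooth affine open subset of $Z$. The extension is holomorphic on all of $Z$, and projecting it to $R_{m,\lambda}$ does not increase any of the norms. So each $\sigma\in R_{m,\lambda}$ extends to a family in $R_{m,\lambda}$ whose mean square norm over the disc is at most its square norm at the centre. Take $\sigma$ extremal for the linear form at the centre and apply Jensen's inequality. This gives (B).

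Applied to $R_{0,0}$, (B) says that $-\log\int e^{-\phi_\zeta}$ is subharmonic. In particular $L$ is convex.

**Proposition 3.2.** *Suppose $L\equiv0$ along an admissible path. Then the ring $R$ has a real grading $\eta$, refining the bigrading, such that $\|\sigma\|_t^2=e^{-at}\|\sigma\|_0^2$ for every $\sigma\in R_{m,\lambda}$ of $\eta$-degree $a$. For $m\ge1$, the graded pieces are orthogonal for every $t$.*

*Proof.* Write $t=\mathrm{Re}\,\zeta$. Let $\sigma_\zeta\in R_{m,\lambda}$ and $\sigma'_\zeta\in R_{m',\lambda'}$ be bounded holomorphic families with $m,m'\ge1$. Put
$$q=|\sigma_\zeta|^2e^{-m\phi_t},\qquad q'=|\sigma'_\zeta|^2e^{-m'\phi_t},$$
and scale so that $q,q'\le\frac12$. In this range $q+q'-qq'$ is a convex, nondecreasing, Lipschitz function of $(\log q,\log q')$; its Hessian has determinant $qq'(1-q-q')$.

For small $\delta>0$, the metric $\phi_t+\delta(q+q'-qq')$ is therefore a convex nondecreasing function of the psh weights $\phi_t$, $\log|\sigma_\zeta|^2$ and $\log|\sigma'_\zeta|^2$. Hence it is psh. Apply (B) to it on $R_{0,0}$, divide by $\delta$, and let $\delta\to0$. Since $L\equiv0$, we find that
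$$\zeta\longmapsto\int(q+q'-qq')\,e^{-\phi_t}\quad\text{is subharmonic.} \tag{3.7}$$

*The norms are flat.* Taking $q'=0$ shows that $\|\sigma_\zeta\|_t^2$ is subharmonic. Let $H$ be the self-adjoint operator on $R_{m,\lambda}$ with $\|\sigma\|_1=\|e^{-H/2}\sigma\|_0$. The maximum principle on the strip, applied to $\sigma_\zeta=e^{\zeta H/2}\sigma$, gives $\|e^{tH/2}\sigma\|_t\le\|\sigma\|_0$. By (B) the same argument applies to the dual norms, and it gives the reverse inequality. Thus
$$\|\sigma\|_t=\|e^{-tH/2}\sigma\|_0\qquad(m\ge1).$$

*The eigenspaces multiply.* Let $H\sigma=a\sigma$ and $H\sigma'=a'\sigma'$. Use (3.7) with the families $e^{a\zeta/2}\sigma$ and $e^{a'\zeta/2}\sigma'$. The integrals of $q$ and $q'$ are constant. Hence
$$\int qq'e^{-\phi_t}=\sum_b e^{(a+a'-b)t}\,\|(\sigma\sigma')_b\|_0^2$$
is concave in $t$, where $(\sigma\sigma')_b$ are the eigencomponents of $\sigma\sigma'$. So only $b=a+a'$ occurs. This grades $R_+=\bigoplus_{m\ge1}R_m$.

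*Degree $m=0$.* By normality, $R_0$ consists of the degree zero fractions $h$ with $hR_+\subset R_+$. The automorphisms $e^{\zeta H}$ therefore extend to $R$. Multiplication by a nonzero eigensection $\sigma\in R_+$ embeds $R_0$ in $R_+$, so the extension is again given by a real grading.

Let $h\in R_{0,\lambda}$ have $\eta$-degree $b$, and let $q=e^{at}|\sigma|^2e^{-m\phi_t}$ as above. The moments $\int q^Ne^{bt}|h|^2e^{-\phi_t}$ are independent of $t$ for $N\ge1$. Since $q$ is bounded and positive almost everywhere, Weierstrass approximation gives the same for $N=0$. ∎

**Theorem 3.3.** *Two shrinkers with isomorphic bigraded rings $R(Z)$ are isomorphic. The group of bigraded automorphisms of $R(Z)$ is reductive.*

*Proof.* The bigraded ring determines $Z=\mathrm{Proj}\,R$ and $V$. So let $\phi_0,\phi_1$ come from two shrinker structures on the same $(Z,V)$.

By §3.1 we have $F_0\asymp F_1$. By (3.1), $V(\phi_1-\phi_0-f_1+f_0)$ is bounded, so
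$$\phi_1-\phi_0=F_1-F_0+O(1+\log F_0).$$
By (3.3) there is a $k$ with $\phi_0^{[-k]}\le\phi_1$ and $\phi_1^{[-k]}\le\phi_0$.

Choose the bases $\sigma_j$ orthonormal for $\phi_0$ and orthogonal for $\phi_1$, with $\|\sigma_j\|^2_{\phi_1}=e^{-a_j}$. The last two inequalities give $|a_j|\le C\deg\sigma_j$. Let $\phi_t$ be the regularized supremum of
$$\phi_0^{[-kt]},\qquad\phi_1^{[-k(1-t)]},\qquad \tfrac1m(\log|\sigma_j|^2+ta_j-\varepsilon_j)\quad(\text{all }m,j).$$
Each competitor is jointly psh. Each is at most $\phi_0$ at $t=0$ and at most $\phi_1$ at $t=1$, by Lemma 3.1(a). Convexity in $t$ gives $\phi_t\le(1-t)\phi_0+t\phi_1$. So the path is admissible, with $|\phi_t-\phi_0|\le CtF_0$ and $|\phi_t-\phi_1|\le C(1-t)F_1$.

Lemma 3.1(c) gives
$$L'(0)=\lim_{t\to0}\frac1t\int(\phi_t-\phi_0)\,d\nu_0\ge\limsup_m\sum p_ja_j/m .$$
At the other end it gives $L'(1)\le\liminf_m\sum p_ja_j/m$. Since $L$ is convex and $L(0)=L(1)=0$, we get $L\equiv0$.

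By Proposition 3.2, $\sigma_j\mapsto e^{a_j/2}\sigma_j$ defines a bigraded ring automorphism $e^{H/2}$. It takes orthonormal bases for $\phi_0$ to orthonormal bases for $\phi_1$. By Lemma 3.1(a), the induced automorphism of $(Z,V)$ pulls back the first Kähler form to the second. It then also matches the normalized potentials.

Now let $g$ be a bigraded automorphism of $R$. After multiplying by scalars $c^m$, it is the natural pullback by an automorphism of $(Z,V)$. Take $\phi_1$ to be the pullback of $\phi_0$ in the argument above. Then $e^{-H/2}g$ is unitary on $R_+$, so the adjoint of $g$ is again an automorphism. The automorphism group acts faithfully on a finite sum of weight spaces in $R_+$. It is an algebraic group closed under adjoints, hence reductive. ∎

## 4. Filtrations and degenerations

### 4.1. Definitions

The total space of $K_X$ has a canonical nowhere vanishing holomorphic $(n+1)$-form $\Omega$. A section of $-mK_X$ is a function on this space, homogeneous of degree $m$ on the fibres.

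Since $-K_X$ is $\Phi$-ample, contracting the zero section along $\Phi$ gives a normal germ $(\Gamma,o)$ whose homogeneous functions span $\mathcal R$. The contraction is crepant. So $\Gamma$ is Gorenstein and canonical, and $\Omega$ generates its canonical sheaf. The same holds for $\Gamma=\mathrm{Spec}\,R(Z)$, as one sees on local index one covers of $Z$. In that case $\Omega$ has bidegree $(m,\lambda)=(1,0)$.

Below, $Q$ denotes either $\mathcal R$, or a finitely generated bigraded domain that is positively graded by $\deg$ and has Gorenstein canonical spectrum. Let $\mathfrak m$ be the ideal of the vertex $o$, and let $\Omega$ generate the canonical module. The multiplier ideal $\mathcal J(\mathfrak a^c)$ consists of the elements $a$ for which $|a|^2|\mathfrak a|^{-2c}|\Omega|^2$ is integrable near $o$.

A *filtration* is a function $w:Q\to[0,\infty]$, compatible with the given gradings, such that
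$$w(a+b)\ge\min(w(a),w(b)),\quad w(ab)\ge w(a)+w(b),\quad C^{-1}\mathrm{ord}_{\mathfrak m}\le w\le C\,\mathrm{ord}_{\mathfrak m}.$$
It is a *valuation* if $w(ab)=w(a)+w(b)$. We identify a grading with the function "least degree occurring".

Put $\mathfrak a_b=\{w\ge b\}$. We call the shifted function $\ell=w-\kappa m$ *subcanonical* if
$$\mathcal J(\mathfrak a_b^{\,c})\subset\mathfrak a_{cb-\kappa}\qquad\text{for all }b,c>0. \tag{4.1}$$
It is a *subcanonical valuation* if $w$ is also a valuation. For example, (4.1) holds when $w$ is divisorial with log discrepancy $\kappa$.

We call $w$ *special* if $\mathrm{gr}_wQ$ is a finitely generated domain with Gorenstein canonical spectrum. We then write $\kappa(w)$ for the $w$-degree of a homogeneous generator of its canonical module. Any other filtration of $Q$, with ideals $\mathfrak a'_b$, induces an *initial filtration* of $\mathrm{gr}_wQ$, with ideals $\mathrm{in}_w(\mathfrak a'_b)$.

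**Lemma 4.1.** *Let $w$ be special. Then $w-\kappa(w)m$ is subcanonical. Moreover, property (4.1) passes from any filtration of $Q$ to its initial filtration, with the same $\kappa$.*

*Proof.* It suffices to prove, for every $\mathfrak m$-primary ideal $\mathfrak a$, that
$$w(\mathcal J(\mathfrak a^c))\ge c\,w(\mathfrak a)-\kappa(w),\qquad \mathcal J((\mathrm{in}_w\mathfrak a)^c)\subset\mathrm{in}_w\mathcal J(\mathfrak a^c). \tag{4.2}$$

Choose homogeneous generators $u_1,\dots,u_N$ of $\mathfrak m$ whose initial forms generate $\mathrm{gr}_wQ$. Write $\mathcal O_{\Gamma,o}=\mathbb C\{u\}/I$. Since $w\asymp\mathrm{ord}_{\mathfrak m}$, the filtration $w$ is the quotient of the monomial filtration with weights $w(u_a)$. Thus $\mathrm{gr}_wQ=\mathbb C[u]/\mathrm{in}\,I$.

Perturb the weight vector to a rational one, inside the smallest rational subspace containing it. A small perturbation does not change the initial forms of finitely many given series. So it does not change $\mathrm{in}\,I$, which is prime and has the same dimension as $I$. By comparing colengths, it does not change the initial ideals of $\mathfrak a$ and $\mathcal J(\mathfrak a^c)$ either. The numbers in (4.2) vary continuously. After scaling, we may therefore assume that the weights are integers.

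Let $\widetilde\Gamma$ be the closure of $\{(u,\zeta):\zeta\ne0,\ \zeta^wu\in\Gamma\}$. This is a flat family with central fibre $\Gamma_0=\mathrm{Spec}\,\mathrm{gr}_wQ$. It is normal and Gorenstein near $\Gamma_0$.

The pullback of a function $a$ on $\Gamma$ vanishes to order $w(a)$ along $\Gamma_0$. The pullback of $\Omega$ generates the relative canonical sheaf away from the prime divisor $\Gamma_0$. So it equals $\zeta^\kappa$ times a generator, and homogeneity shows that $\kappa=\kappa(w)$.

Let $a\in\mathcal J(\mathfrak a^c)$. Integrate $|a|^2|\mathfrak a|^{-2c}|\Omega|^2$ over a small ball in the fibre $\widetilde\Gamma_\zeta$ near a general point of $\Gamma_0$. This shows that $|\zeta|^{2(w(a)+\kappa-cw(\mathfrak a))}$ stays bounded as $\zeta\to0$, which is the first half of (4.2).

For an ideal $\mathfrak b$, let $\widetilde{\mathfrak b}$ be the $\zeta$-saturation of its pullback to $\widetilde\Gamma$. It restricts to $\mathrm{in}_w\mathfrak b$ on $\Gamma_0$. The ideals $\mathcal J(\widetilde{\mathfrak a}^c)$ and $\widetilde{\mathcal J(\mathfrak a^c)}$ agree away from $\Gamma_0$, so the first is contained in the second. The restriction theorem [La, §9.5] states that
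$$\mathcal J\big((\widetilde{\mathfrak a}|_{\Gamma_0})^c\big)\subset\mathcal J(\widetilde{\mathfrak a}^c)|_{\Gamma_0}.$$
Its proof uses only resolution and relative vanishing, so it applies to analytic germs. This gives the second half of (4.2). ∎

### 4.2. Polystability

Let $\ell$ be a shifted filtration of $R(Z)$. Choose the homogeneous orthonormal bases $\sigma_j$ to be compatible with $\ell$, and put
$$S_m(\ell)=\sum_jp_j\,\ell(\sigma_j)/m .$$
This number depends only on the jumping numbers of $\ell$ on the spaces $R_{m,\lambda}$.

**Theorem 4.2.** *If $\ell=w-\kappa m$ is subcanonical on $R(Z)$, then $\limsup S_m(\ell)\le0$. If equality holds, then $\ell$ is a real grading of $R(Z)$ refining the bigrading. In that case $\mathrm{gr}_\ell R(Z)\cong R(Z)$.*

*Proof.* Let $\mathcal B$ be the set of nonzero homogeneous sections with $m\ge1$ and $|\sigma|^2e^{-m\phi}\le1$. For $t\ge0$ let $\phi_t$ be the regularized supremum
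$$\phi_t=\Big(\sup_{\sigma\in\mathcal B}\ \tfrac1m\big(\log|\sigma|^2+t\,\ell(\sigma)\big)\Big)^*.$$
By separability, a countable subset of $\mathcal B$ gives the same supremum.

Clearly $\phi_0\le\phi$. Lemma 3.1(c), with $a_j=0$ and $\psi=\max(\phi_0-\phi,-1)$, shows that $\phi_0=\phi$. Since $-\kappa m\le\ell\le C\deg$, we have
$$\phi-\kappa t\le\phi_t\le\phi^{[Ct]}.$$
So the path is admissible on bounded intervals. As in Theorem 3.3, Lemma 3.1(c) gives
$$L'(0)\ge\limsup S_m(\ell). \tag{4.3}$$

We claim that for homogeneous $\sigma\in R_m$, with $m\ge0$,
$$\int_0^\infty e^{at}\|\sigma\|_t^2\,dt<\infty\quad\Longrightarrow\quad\ell(\sigma)\ge a. \tag{4.4}$$
Put $c=a+(m+1)\kappa$. We may assume $c>\kappa$, since otherwise the conclusion follows from $w\ge0$. Also $\kappa>0$, by (4.1) with a small exponent.

Regard sections as functions on $\Gamma$, and put
$$\Psi=\sup_{\tau\in\mathcal B}\frac{\log|\tau|^2}{w(\tau)} .$$
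Up to a null set, $\{\Psi\le-t\}$ is the disc bundle $\{\alpha\in K_Z:|\alpha|^2e^{\phi_t}\le e^{-\kappa t}\}$. For $t=0$ this set contains a neighbourhood of $o$, because $\phi$ is locally bounded. Integration along the discs gives
$$\int_{\{\Psi\le-t\}}|\sigma|^2|\Omega|^2=C_m\,e^{-(m+1)\kappa t}\|\sigma\|_t^2 .$$
So the hypothesis of (4.4) implies that $|\sigma|^2e^{-c\Psi}|\Omega|^2$ is integrable near $o$.

The strong openness theorem [GZ2, Ph] says that if psh functions $\Psi_k$ increase almost everywhere to a psh function, then its multiplier ideal is the union of theirs. Apply this on a resolution of $\Gamma$, along the compact fibre over $o$. It lets us replace $\Psi$ by the maximum $\Psi'$ over finitely many $\tau_1,\dots,\tau_k\in\mathcal B$.

For large $N$, let $\mathfrak b$ be the ideal generated by the powers $\tau_l^{\lfloor N/w(\tau_l)\rfloor}$. Then $\mathfrak b\subset\mathfrak a_{N-C}$, and $\log|\mathfrak b|^2\ge N\Psi'$ near $o$. Hence $\sigma\in\mathcal J(\mathfrak a_{N-C}^{\,c/N})$. Apply (4.1) and let $N\to\infty$. We get $w(\sigma)\ge c-\kappa$, which proves (4.4).

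Now take $\sigma=1$. Since $\ell(1)=0$, the integral $\int_0^\infty e^{at-L(t)}dt$ diverges for every $a>0$. As $L$ is convex, $L'\le0$ everywhere. With (4.3) this proves the inequality.

If equality holds, then $L\equiv0$, and Proposition 3.2 gives a grading $\eta$, the same on every interval $[0,t]$. By (4.4) we have $\ell\ge\eta$.

For $m\ge1$, the definition of $\phi_t$ gives $\|\sigma\|_t^2\le C_\sigma e^{-t\ell(\sigma)}$, so $\ell\le\eta$ on $R_+$. For $h\in R_0$, apply this to $h^N\sigma$ and let $N\to\infty$. Thus $\ell=\eta$. ∎

**Corollary 4.3.** *Let $\eta$ be a real grading of $R(Z)$ that refines the bigrading and gives $\Omega$ degree zero. Then $S_m(\eta)\to0$.*

*Proof.* For large $N$, the gradings $N\deg\pm\eta$ are positive and special, with $\kappa=N(n+1)$. By Lemma 4.1, both $N\lambda\pm\eta$ are subcanonical. Apply Theorem 4.2, and use $S_m(\lambda)\to0$ from Lemma 3.1(b). ∎

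### 4.3. Uniqueness of two-step degenerations

**Definition 4.4.** A shrinker $Z$ is a *model* of $Q$ if there are

1. a filtration $w=\ell+(n+1)m$ of $Q$ such that $\mathcal A=\mathrm{gr}_wQ$, bigraded by $(m,\ell)$, is finitely generated;
2. a filtration $w_1$ of $\mathcal A$ such that $\mathrm{gr}_{w_1}\mathcal A\cong R(Z)$ as bigraded rings.

**Theorem 4.5.** *In this situation $\ell$ is the unique minimizer of $\mathbb W$ among subcanonical valuations of $Q$, and $\mathbb W(\ell)=\Theta(Z)$. Any two models of $Q$ are isomorphic.*

*Proof.* The ring $\mathcal A$ is a domain, because $R(Z)$ is. Gorenstein rational singularities are stable under deformation [El], so $\mathrm{Spec}\,\mathcal A$ is Gorenstein and canonical. As in Lemma 4.1, its canonical generator specializes to that of $R(Z)$, and so has bidegree $(1,0)$. Thus $w$ is special with $\kappa(w)=n+1$, and $\ell$ is a subcanonical valuation. Lemma 3.1(b) gives $\mathbb W(\ell)=\Theta(Z)$, as a true limit.

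*The first degeneration is unique.* Let $\ell'$ be another subcanonical valuation. Take its initial filtration on $\mathcal A$, and then on $R(Z)$. The result is subcanonical by Lemma 4.1. Let $\lambda'_j$ be its values on a compatible basis $\sigma_j$. The pairs $(\lambda_j,\lambda'_j)$ are the joint jumping numbers of $\ell$ and $\ell'$ on $Q_m$.

Put $\delta_j=(\lambda_j'-\lambda_j)/m$. Theorem 4.2 and Lemma 3.1(b) give $\limsup\sum p_j\delta_j\le0$. Also
$$\frac{\sum e^{-\lambda_j'/m}}{\sum e^{-\lambda_j/m}}=1-\sum p_j\delta_j+\sum p_j\,(e^{-\delta_j}-1+\delta_j). \tag{4.5}$$
The last sum has nonnegative terms, so $\mathbb W(\ell')\ge\mathbb W(\ell)$.

Suppose $\ell'(u)\ne\ell(u)$ for some $u\in Q_{m_0}$. By Lemma 3.1(b) and the linear equivalence of filtrations, there are subspaces $E_k\subset Q_k$ of dimension at least $ck^n$ such that $|\ell|,|\ell'|\le Ck$ on $E_k\setminus0$. Fix a large $N$ and put $m=(Nm_0+1)k$.

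On the nonzero elements of $u^{Nk}E_k\subset Q_m$, the ranges of $\ell$ and $\ell'$ are $O(m)$ and are separated by a gap of length at least $k$. Hence at least $ck^n$ indices $j$ have $|\lambda_j'-\lambda_j|\ge k$ and $\lambda_j=O(m)$. For these $m$, the last sum in (4.5) is bounded below by a positive constant. Thus $\mathbb W(\ell')>\mathbb W(\ell)$.

*The second degeneration is unique.* Let $Z'$ be another model. We have just shown that it has the same $\ell$, and hence the same $\mathcal A$. Let $w_2$ be its filtration of $\mathcal A$.

The function $\ell_2=w_2-\kappa(w_2)m$ is subcanonical by Lemma 4.1. Its jumping numbers on $\mathcal A_{m,\lambda}$ are the degrees of a grading of $R(Z')$ that gives $\Omega$ degree zero. So $S_m(\ell_2)\to0$ by Corollary 4.3.

The initial filtration of $\ell_2$ on $R(Z)=\mathrm{gr}_{w_1}\mathcal A$ is subcanonical and has the same jumping numbers. The equality case of Theorem 4.2 therefore applies to it. The same holds with $Z$ and $Z'$ exchanged. Hence
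$$R(Z)\cong\mathrm{gr}_{w_2}\mathrm{gr}_{w_1}\mathcal A\cong\mathrm{gr}_{w_1}\mathrm{gr}_{w_2}\mathcal A\cong R(Z')$$
as bigraded rings. Theorem 3.3 completes the proof. ∎

**Corollary 4.6.** *The set $\Sigma$ of all weights $\lambda$ of all $n$-dimensional shrinkers is countable.*

*Proof.* Identify the character group of $\mathbb T$ with $\mathbb Z^d$. Then $\lambda$ is a linear function of the character. There are only countably many Hilbert series of finitely generated $\mathbb Z^{1+d}$-graded rings with finite-dimensional pieces.

Suppose $Z$ and $Z'$ have the same Hilbert series. The weight function $\lambda'$ of $Z'$ then defines a grading of $R(Z)$ that gives $\Omega$ degree zero, with $\lambda'+(n+1)m$ positive. So $\lambda'$ is a subcanonical valuation, and $\mathbb W(\lambda')=\Theta(Z')$. Since $Z$ is a model of $R(Z)$, Theorem 4.5 gives $\Theta(Z')\ge\Theta(Z)$, with equality only if $\lambda'=\lambda$. By symmetry, equality holds. ∎

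## 5. Every tangent flow is a model

### 5.1. Compactness and approximation of sections

**Lemma 5.1.** *Let $u$ be a holomorphic section of $-mK_X$ on a unit ball $B\subset X_U$ of $\omega_s$, with $s$ large. Let $k\ge0$ and $q=|u|^2_{\omega_s}e^{-kP_s}$. At the centre of $B$,*
$$q+|d\sqrt q|^2\le C_{m,k}\int_Bq\,\omega_s^n .$$

*Proof.* Rescale the flow by $e^s$, so that $\omega_s$ is its time $-1$ slice. Extend $q$ to times in $[-2,-1]$, using the rescaled metrics and $e^sP$. Put $\Psi=-\log q$ and $\Box=\partial_t-\Delta$. Away from the zeros of $u$, (F1) and (F2) give
$$\Box\Psi=0,\qquad|\Delta\Psi|\le C,\qquad|\partial\bar\partial\Psi|\le C(1+|\mathrm{Ric}|).$$
Moser iteration bounds $q$ on $\frac12B$ at time $-1$ by $C\int_Bq\,\omega_s^n$. Since $|\partial_t\Psi|\le C$, we may scale $u$ so that $q\le1$ on $\frac12B\times[-2,-1]$. It remains to bound the gradient by a constant.

Set
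$$E=q|\partial\Psi|^2,\qquad D=q\big(|\Psi_{ab}-\Psi_a\Psi_b|^2+|\Psi_{a\bar b}|^2\big).$$
These are the squared norms of the first and second covariant derivatives of $u$, so they are smooth. From $\Box|\partial\Psi|^2=-|\Psi_{ab}|^2-|\Psi_{a\bar b}|^2$ we get
$$\Box q=-E,\qquad|\partial q|^2=qE,\qquad\Box E\le-D+2|\partial\bar\partial\Psi|E,\qquad|\partial E|^2\le2DE .$$
Therefore
$$\begin{aligned}\Box\big((8+q)E\big)&\le-E^2-8D+2E\sqrt{2D}+18|\partial\bar\partial\Psi|E\\&\le-\tfrac12E^2+C_1(1+|\mathrm{Ric}|^2).\end{aligned}$$
Now $\Box\,\mathrm{Sc}=|\mathrm{Ric}|^2$ and $|\mathrm{Sc}|\le C_2$. So the nonnegative function $G=(8+q)E+C_1(C_2-\mathrm{Sc})$ satisfies $\Box G\le-cG^2+C$. The maximum principle for $(t+1+\delta)\chi^2G$, with $\chi$ from (F5), bounds $G$ at the centre at time $-1$. ∎

Put $r=10C_0$ and $B_s=B_{\omega_s}(x,r)$. For sections on $X$ we write
$$\|u\|_s=\sup_{B_s}|u|_{\omega_s}.$$
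By (F1), $\Phi(B_s)$ has diameter $O(e^{-s/2})$. So every germ in $\mathcal R_m$ is defined on $B_s$ for large $s$. By (F3) and the scalar curvature bound, for $k\ge1$,
$$B_s\subset B_{\omega_s}(x,8C_0e^{k/2})\subset B_{s-k},\qquad\|u\|_{s+k}\le e^{Cmk}\|u\|_s . \tag{5.1}$$

Fix a sequence $s_i$ with limit $Z$ as in (F4). We write $u_i\to\sigma$ if two conditions hold. On each ball $B_{\omega_{s_i}}(x,\rho)$, the $u_i$ are eventually holomorphic and uniformly bounded. On $Z^{\rm reg}$, $\iota_i^*u_i\to\sigma$ locally uniformly.

Every sequence satisfying the first condition has a convergent subsequence. By Lemma 5.1 the functions $|u_i|$ are locally uniformly Lipschitz. Since $Z^{\rm reg}$ is dense, $\|u_i\|_{s_i}=1$ forces $\sigma\ne0$.

By (F3) and (F4), $\int d(z_k,\cdot)^2d\nu\le C_0^2$ for all $k$. The set
$$O=\Big\{p\in Z:\int d(p,\cdot)^2d\nu<4C_0^2\Big\}$$
is open, bounded and $\mathbb T$-invariant. It satisfies $z_k\in O\subset B(z_k,3C_0)$ for every $k$. If $u_i\to\sigma=\sum\sigma_\mu$, then averaging $\gamma_{-k}^*\sigma$ against the characters of $\mathbb T$ gives
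$$e^{-\mu k}\sup_O|\sigma_\mu|_\omega^2\le\liminf_i\|u_i\|^2_{s_i+k} \tag{5.2}$$
for each $k\in\mathbb R$ for which the right side is defined.

**Lemma 5.2.** *For every $\sigma\in R_m(Z)$ there are sections $u_i$, holomorphic near $X_y$, with $u_i\to\sigma$.*

*Proof.* First, $H^1(Z^{\rm reg},\mathbb R)=0$. Indeed, $Z$ is simply connected with rational singularities, so a log resolution has $H^1=0$. Its exceptional divisors are independent in $H^2$ by the negativity lemma. The Gysin sequence gives the claim.

Let $K\subset Z^{\rm reg}$ be a compact domain, and suppress $\iota_i$ from the notation. By (F2), the exterior derivatives of the forms $d^cP_{s_i}-d^cf$ tend to zero smoothly on compact sets. On any larger domain $K'$, these forms are therefore closed up to errors tending to zero. Choose $K'$ so that $H_1(K,\mathbb R)\to H_1(K',\mathbb R)$ is zero. Then the closed parts are exact on $K$. So there are nowhere zero functions $e_i$ on $K$ with
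$$|e_i|^2=e^{P_{s_i}-f},\qquad e_i^{-1}\bar\partial e_i\to0 .$$

Give sections of $-mK_X$ over $X_U$ the norm
$$\int|u|^2_{\omega_{s_i}}e^{-(m+1)P_{s_i}}\omega_{s_i}^n .$$
They are $n$-forms with values in $-(m+1)K_X$, whose metric has curvature $(m+1)\omega_{s_i}$. Since $X_U$ is weakly pseudoconvex, the Hörmander–Demailly estimate solves $\bar\partial$ with a uniform constant.

By (S3) and (3.2), there are cutoffs $\chi\in C_c^\infty(Z^{\rm reg})$ tending to $1$ for which $\bar\partial(\chi\sigma)$ and $\bar\partial\chi$ tend to zero in the weighted $L^2$ norms on $Z$. Transplant $\chi e_i^{m+1}\sigma$ and $\chi e_i$ to $X_U$ and correct them to be holomorphic. Let $\chi$ and $K$ vary sufficiently slowly with $i$. We obtain sections $v_i$ and functions $h_i$ on $X_U$, with bounded weighted norms, such that
$$v_i/e_i^{m+1}\to\sigma,\qquad h_i/e_i\to1\qquad\text{in }L^2_{\rm loc}(Z^{\rm reg}).$$

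By Lemma 5.1, the functions $|v_i|e^{-(m+1)P_{s_i}/2}$ and $|h_i|e^{-P_{s_i}/2}$ are uniformly bounded and uniformly Lipschitz on balls of fixed radius about $x$. The second therefore converges uniformly on these balls to the positive function $e^{-f/2}$. Hence $u_i=v_i/h_i^{m+1}\to\sigma$. Finally, $h_i$ is constant on $X_y$ and $h_i(x)\ne0$, so $u_i$ is holomorphic near $X_y$. ∎

### 5.2. Decay rates

Fix $m$ and a real number $\lambda\notin\Sigma$. For a nonzero section $u$ of $-mK_X$ put
$$a(s)=\log\|u\|_s^2+\lambda s .$$

**Lemma 5.3.** *There are an integer $N$ and a time $s_0$ with the following property. If $s\ge s_0$ and $u\neq0$ is bounded and holomorphic on $B_{s-N}$, then*
$$a(s)\le\max_{k\in\mathbb Z,\,|k|\le N}a(s+k)-1 .$$

*Proof.* Otherwise there are $s_i,N_i\to\infty$ and sections $u_i$ with $\|u_i\|_{s_i}=1$ and $\|u_i\|^2_{s_i+k}\le e^{1-\lambda k}$ for integers $|k|\le N_i$. By (5.1), a subsequence converges to some $\sigma\ne0$ on some tangent flow. By (5.2),
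$$\sup_O|\sigma_\mu|^2\le e^{1+(\mu-\lambda)k}\qquad\text{for all }k\in\mathbb Z.$$
Since $\mu\ne\lambda$, every $\sigma_\mu$ vanishes. This is a contradiction. ∎

Put $\bar a(s)=\max\{a(s),\dots,a(s+N-1)\}$. The lemma gives
$$\bar a(s)\le\max\{\bar a(s-N),\bar a(s+N)\}-1.$$
Suppose $u$ is bounded and holomorphic on $B_{s_*}$, with $s_*\ge s_0$. Along the progression $s_*+N\mathbb N$, exactly one of the following holds:

* **(−)** $\bar a$ decreases by at least $1$ at every step;
* **(+)** $\bar a$ increases at some step, and then increases by at least $1$ at every later step.

By Corollary 4.6 this applies to a dense set of $\lambda$. Together with (5.1), it shows that the limit $\ell(u)$ in Theorem B exists. Case (−) means $\ell(u)>\lambda$, and case (+) means $\ell(u)<\lambda$.

We check that $w=\ell+(n+1)m$ is a filtration of $\mathcal R$. The inequalities for sums and products are clear. By (F1), we have $\ell\ge-nm$ on $\mathcal R_m$, and $\ell\ge1$ on functions vanishing at $y$. So $w\ge\mathrm{ord}_{\mathfrak m}$.

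Also by (F1), $B_s$ contains a coordinate ball of radius $e^{-Cs}$ about $x$, and $\omega_s^n\ge e^{-Cs}\omega(0)^n$. Hence $w(u)\le C(\mathrm{ord}_xu+m)$. The function $\mathrm{ord}_x+m$ is a divisorial valuation centred at $o\in\Gamma$. By Izumi's inequality [Iz], it is at most $C\,\mathrm{ord}_{\mathfrak m}$.

**Lemma 5.4.** *Let $E\subset\mathcal R_m$ be finite-dimensional, with $\lambda_-\le\ell\le\lambda_+$ on $E\setminus0$. Every sequence $u_i\in E$ with $\|u_i\|_{s_i}=1$ subconverges to a nonzero element of $R_m(Z)$ with weights in $[\lambda_-,\lambda_+]$.*

*Proof.* Take $\lambda>\lambda_+$ outside $\Sigma$. Every nonzero element of $E$ is in case (+). Increase at a given step is an open condition, and it persists at later steps. By compactness of $\mathbb P(E)$, it holds on all of $E\setminus0$ from some step on.

With (5.1), this gives $a(s')\le a(s)+C$ for all large $s'\le s$, uniformly on $E\setminus 0$. Thus $\|u_i\|^2_{s_i-k}\le Ce^{\lambda k}$ for each $k\ge0$ and all large $i$. So a subsequence converges, and (5.2) excludes weights above $\lambda$.

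For $\lambda<\lambda_-$ outside $\Sigma$, case (−) and (5.1) give $\|u_i\|^2_{s_i+k}\le Ce^{-\lambda k}$ for $k\ge1$. Then (5.2) excludes weights below $\lambda$. ∎

### 5.3. The graded ring

**Proposition 5.5.** *Every tangent flow $Z$ at $x$ is a model of $\mathcal R$, with $\ell$ the decay rate.*

*Proof.* Let $\mathcal A=\mathrm{gr}_\ell\mathcal R$. In $\mathcal R_m$ choose a complement $E_{m,\lambda}$ to $\{\ell>\lambda\}$ inside $\{\ell\ge\lambda\}$, and identify it with $\mathcal A_{m,\lambda}$.

*Dimensions.* For each $i$, choose a basis of $E_{m,\lambda}$ in which $\|\cdot\|_{s_i}$ is uniformly equivalent to the Euclidean norm. By Lemma 5.4, these bases subconverge to independent elements of $R_{m,\lambda}$. So $\dim\mathcal A_{m,\lambda}\le\dim R_{m,\lambda}$.

Conversely, let $\lambda\notin\Sigma$. Lemma 5.2 gives linear maps $T_i$ from $\bigoplus_{\mu<\lambda}R_{m,\mu}$ to sections on $X$, with $T_i\sigma\to\sigma$. We claim that for large $i$ they induce injections into $\mathcal R_m/\{\ell>\lambda\}$.

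If not, there are unit vectors $\sigma_i\to\sigma$ such that $u_i=T_i\sigma_i$ is in case (−) along $s_i+N\mathbb N$. Then $\|u_i\|^2_{s_i+k}\le Ce^{-\lambda k}$ for $k\in\mathbb N$. By (5.2), $\sigma$ has no weights below $\lambda$, which is absurd.

Thus $\dim\mathcal A_{m,\lambda}=\dim R_{m,\lambda}$ in every bidegree. Along a diagonal subsequence we obtain isomorphisms $I_i:R_{m,\lambda}\to E_{m,\lambda}$ with $I_i\sigma\to\sigma$.

*Products.* For $\sigma\in R_{m,\lambda}$ and $\sigma'\in R_{m',\lambda'}$ write
$$I_i\sigma\cdot I_i\sigma'=I_i\sigma_i''+u_i,\qquad\sigma_i''\in R_{m+m',\lambda+\lambda'} .$$
Here $u_i$ lies in a fixed finite-dimensional space on which $\ell>\lambda+\lambda'$. By Lemma 5.4, normalized limits of the $u_i$ have only weights above $\lambda+\lambda'$. So they cannot cancel normalized limits of the $I_i\sigma_i''$.

It follows that both terms on the right are bounded, and then that $\sigma''_i\to\sigma\sigma'$. In other words, the multiplication of $\mathcal A$, transported by $I_i$, converges in each pair of bidegrees to the multiplication of $R$.

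*Finite generation.* Choose $d$ such that $E=\bigoplus_{0<\deg\le d}R_{m,\lambda}$ generates $R$. The maps $I_i$ define homomorphisms $\mathrm{Sym}\,E\to\mathcal A$ whose image does not depend on $i$. In each bidegree they are surjective for large $i$, by the convergence of products. Hence they are surjective, and $\mathcal A$ is finitely generated.

*Degeneration.* The kernels of these homomorphisms lie in one orbit of the reductive group $G$ of bigraded linear automorphisms of $E$. They converge to the ideal of $R$ in the multigraded Hilbert scheme, which is projective [HS]. The stabilizer of the limit is the group of bigraded automorphisms of $R$. It is reductive by Theorem 3.3.

By Luna's slice argument [Do, Proposition 1], a point with reductive stabilizer in the closure of a $G$-orbit is the limit of some point of that orbit under a one-parameter subgroup. The weights of this subgroup define a filtration of $\mathcal A$ with associated graded ring $R$. To make the weights positive, add a large multiple of an integral positive grading obtained by perturbing and scaling $\deg$. This does not change the limit, because the ideals are bihomogeneous. We have obtained the filtration $w_1$ of Definition 4.4. ∎

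## 6. Proofs of the main results

**Proof of Theorem A.** By Proposition 5.5, every tangent flow at every point of $X_y$ is a model of $\mathcal R$. The ring $\mathcal R$ depends only on the germ $(X,X_y)$. By Theorem 4.5, it has only one model up to isomorphism. ∎

**Proof of Theorem B.** The existence of $\ell$ was shown in §5.2. Parts (1) and (2), and the equality $\mathbb W(\ell)=\Theta(Z)$, follow from Proposition 5.5 and Theorem 4.5. It remains to identify $\mathbb W(\ell)$ with the infimum over divisorial valuations.

Up to scaling, the $\mathbb C^*$-invariant divisorial valuations of $\Gamma$ centred at $o$ have the form $v+bm$, with $v$ divisorial or trivial. Their log discrepancy is $A_X(v)+b$; see [BHJ, §4]. So each $v-mA_X(v)$ is subcanonical, and its weighted volume is at least $\mathbb W(\ell)$.

Conversely, let $w'$ be a rational perturbation of $w=\ell+(n+1)m$, as in Lemma 4.1. It is a multiple of the valuation of the exceptional divisor of a weighted blow-up. The computation of the pullback of $\Omega$ in that lemma shows that its log discrepancy is $\kappa(w')$. So $w'-\kappa(w')m$ has the form $v-mA_X(v)$.

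The associated graded ring of $w'$ is again $\mathcal A$. As $w'\to w$, the degrees given by $w'-\kappa(w')m$ differ from $\lambda$ by $o(1)\deg$. By the counting bound in Lemma 3.1(b), the weighted volumes converge to $\mathbb W(\ell)$. ∎

**Proof of Corollary C.** The germ $(\Gamma,o)$ is the analytic germ of $\mathrm{Spec}\,R(M)$ at its vertex. The grading $\deg$ gives a filtration of $\mathcal R$ with associated graded ring $R(M)$. So $M$ is a model of $\mathcal R$, and hence it is the tangent flow. Since $M$ is smooth, the convergence in (F4) is smooth.

For the curvature bound, suppose that $|\mathrm{Rm}(\omega_{s_i})|(p_i)\to\infty$. We may assume $p_i\to x$ in $X$. Let $M$ be the asymptotically conical tangent flow at $x$, and fix a large $D$.

Let $s_i'\le s_i$ be the last time at which $d_{s'_i}(p_i,x)\le D$. Then $s_i'\to\infty$, because $p_i\to x$. Smooth convergence rules out $s_i'=s_i$ for large $i$. Hence $d_{s_i'}(p_i,x)=D$.

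The limiting base points lie in the bounded set $O\subset M$, which does not depend on $D$. Fix any radius $\rho$. If $D$ is large enough, then for large $i$ the ball $B_{\omega_{s_i'}}(p_i,\rho)$ is as close to Euclidean as we wish.

In the flow rescaled by $e^{s'_i}$, the remaining time is $1$. For $\rho$ large, Perelman's pseudolocality theorem [Pe, Theorem 10.3] bounds the curvature at $p_i$ throughout that time. Thus $|\mathrm{Rm}(\omega_{s_i})|(p_i)\le Ce^{s_i'-s_i}\le C$, a contradiction.

Finally, suppose that $\Phi$ is the blow-up of a smooth point. The germ along the exceptional divisor is that of the blow-up of $\mathbb C^n$ at the origin, which carries the asymptotically conical shrinker of [FIK]. Every other fibre is a point and is modelled on flat $\mathbb C^n$. Both conclusions therefore apply. ∎
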